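\documentclass{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\Q{\mathbb{Q}}
\newcommand\Ql{\overline{\mathbb{Q}}_\ell}
\newcommand\Kb{\overline{K}}
\newcommand\OO{\mathcal{O}}
\newcommand\R{\mathbf{R}}
\newcommand\pH{{}^{\mathfrak p}\mathcal H}
\newcommand\crys{\mathrm{crys}}
\newcommand\IC{\mathrm{IC}}
\newcommand\step[1]{\par\medskip\noindent\emph{#1}\par\smallskip}

\title[Generic vanishing for Witt vector cohomology]{Generic vanishing and Chen-Jiang decompositions for Witt vector cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
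\maketitle

\begin{abstract}
We prove the generic vanishing theorem of Green and Lazarsfeld for the rational Witt vector cohomology of an arbitrary smooth projective variety in characteristic $p$, with exceptional loci contained in torsion translates of abelian subvarieties. For generically finite morphisms to abelian varieties we obtain a Chen-Jiang decomposition of the direct image of the Witt canonical sheaf. We also prove the higher-dimensional Castelnuovo-de Franchis inequality $\chi(\omega_X)\ge q-\dim X$ for weakly ordinary varieties without irregular fibrations.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f\colon X\to A$ be a morphism from a smooth projective variety to an abelian variety. Over $\mathbb C$, the locus of $\alpha\in\hat A$ with $H^i(X,f^*\alpha)\ne0$ has codimension at least $\dim f(X)-i$, and is a finite union of torsion translates of abelian subvarieties \cite{GL87,GL91,Sim}. This is reflected in the Chen-Jiang decomposition
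\[
f_*\omega_X\cong\bigoplus_i\alpha_i\otimes\pi_i^*\mathscr F_i,
\]
in which the $\alpha_i$ have finite order and the $\mathscr F_i$ are M-regular sheaves on quotients of $A$. Chen and Jiang \cite{CJ} found it for generically finite $f$, and Pareschi, Popa and Schnell \cite{PPS} for all $f$. Villadsen \cite{Vil} showed that variations of Hodge structure suffice for the proof. We ask what remains of these statements when no Hodge theory is available.

From now on the ground field $k$ is algebraically closed of characteristic $p>0$. Generic vanishing for $f_*\omega_X$ is then false \cite{HK,Fil}. Hacon and Patakfalvi \cite{HP16,HP22} proved a substitute which holds up to nilpotence of the Cartier operator, and Baudin \cite{BauGV} refined it. The loci in that theory are known to be linear when $A$ has no supersingular factor. The theory concerns sheaves on $A$, and passing back to $X$ is delicate, since Grauert-Riemenschneider vanishing fails even up to nilpotence. Baudin showed that it does hold for the Witt canonical sheaf $W\omega_X=W\Omega_X^{\dim X}$ after inverting $p$ \cite{BauGR}. He deduced that $\chi(\omega_X)\ge0$ for $X$ weakly ordinary of maximal Albanese dimension \cite{BauEu}.

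We show that the classical picture returns for rational Witt vector cohomology. Let $\hat A'\subset\hat A(k)$ be the group of points of finite order prime to $p$, and let $[\alpha]$ be the Teichm\"uller lift of $\alpha\in\hat A'$, an invertible $W\OO_A$-module. By a \emph{quotient} $\pi\colon A\to B$ we mean a quotient by an abelian subvariety, so that $\hat B\subset\hat A$. A \emph{coset} is a set $\alpha+\hat B'$ with $\alpha\in\hat A'$, and its codimension is $\dim A-\dim B$.

\begin{mainthm}\label{thm:A}
Let $f\colon X\to A$ be any morphism from a smooth projective variety to an abelian variety. For every $i$, the set
\[
V^i_W(f)=\{\alpha\in\hat A'\mid H^i(X,f^*[\alpha])\otimes\Q\ne0\}
\]
is contained in a finite union of cosets $\alpha_j+\hat B_j'$, where the image of $X$ in each $B_j$ has dimension at most $i$. In particular, these cosets have codimension at least $\dim f(X)-i$.
\end{mainthm}

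No liftability, separability or ordinarity is assumed, and $A$ may be supersingular.

For the decomposition, let $W=W(k)$ and let $\Kb$ be an algebraic closure of $W[1/p]$. In Section \ref{sec:artin} we attach a \emph{Witt canonical sheaf} to each Artin representation of the function field of a subvariety of $A$. These sheaves can be twisted by finite order characters of $\pi_1(A)$, and they have a pullback $\pi^\sharp$ along quotients. We call such a sheaf $\mathscr F$ \emph{M-regular} if, for each $j>0$, the set of $\alpha\in\hat A'$ with $H^j(A,\mathscr F\otimes[\alpha])\ne0$ lies in finitely many cosets of codimension greater than $j$.

\begin{mainthm}\label{thm:B}
Suppose $f\colon X\to A$ is generically finite onto its image. Then
\[
f_*W\omega_X\otimes_W\Kb\cong\bigoplus_i\,[\chi_i]\otimes\pi_i^\sharp\mathscr F_i,
\]
where each $\chi_i$ is a character of $\pi_1(A)$ of finite order, each $\pi_i\colon A\to B_i$ is a quotient, and each $\mathscr F_i$ is an M-regular Witt canonical sheaf on $B_i$.
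\end{mainthm}

Euler characteristics of Witt vector cohomology change under twisting, so numerical consequences do not follow directly from these theorems. We get them from an infinitesimal version of Theorem \ref{thm:A}. Put $n=\dim X$, and let
\[
\chi_\lambda(X)=\sum_i(-1)^{n-i}\dim H^i_\crys(X)_\lambda,
\]
where the subscript denotes the part of slope $\lambda$ in rational crystalline cohomology.

\begin{mainthm}\label{thm:C}
Suppose $f\colon X\to A$ is generically finite onto its image, with $n\ge1$, and let $r$ be the $p$-rank of $A$.
\begin{enumerate}
\item If no simple factor of $A$ has $p$-rank zero, then $\chi_\lambda(X)\ge0$ for all $0\le\lambda<1$.
\item Suppose $r\ge1$, and $X\to B$ is generically finite onto its image for every non-zero quotient $B$ of $A$. Then
\[
\chi_0(X)\ge r-n,\qquad h^i(X,\OO_X)\ge i(r-i)+1\quad\text{for }0\le i\le\min(n,r).
\]
\end{enumerate}
\end{mainthm}

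The condition on quotients in (2) is automatic when $A$ is simple. For $\lambda=0$ and $A$ ordinary, part (1) is due to Baudin \cite{BauEu}. Part (2) gives counterparts of inequalities of Pareschi-Popa \cite{PP} and Catanese \cite{Cat}. For weakly ordinary $X$ it yields $\chi(\omega_X)\ge q-n$, exactly as over $\mathbb C$ (Corollary \ref{cor:cdf}).

The method is to replace Hodge structures by Frobenius slopes. Over $\mathbb C$, generic vanishing can be obtained by applying the decomposition theorem to $f$ and treating each perverse summand separately \cite{PS,KW,Sch}. Hodge theory shows that the summands with small support do not contribute to the cohomology of $\OO_X$. Here those summands have slopes at least $1$, by the relation between coniveau and slopes exploited by Esnault \cite{Esn}, so Witt vector cohomology does not see them. The remaining summands are controlled by the $\ell$-adic theorems of Weissauer \cite{Wei} and Esnault-Kerz \cite{EK}. For Theorem \ref{thm:C} we show that each slope below $1$ splits off from their cohomology, compatibly with cup product by classes of slope zero. We then use the linear complexes of Lazarsfeld and Popa \cite{LP}.

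These results fall short of the complex theory in two respects. We prove Theorem \ref{thm:B} in the original generality of Chen and Jiang, and not for arbitrary morphisms as in \cite{PPS,Vil}. Also, Theorem \ref{thm:A} and M-regularity bound the support loci from above, and we do not claim that these loci are themselves unions of cosets.

\section{Preliminaries}

Fix a prime $\ell\ne p$ and embeddings of $\overline\Q$ in $\Ql$ and $\Kb$. Representations of finite groups are taken over $\overline\Q$. We write $H^i(T)$ for $H^i(T,\Ql)$, and $H^i_\crys(T)$ for crystalline cohomology tensored with $\Kb$. Smooth projective varieties in this section are equidimensional, but may be disconnected.

\subsection{Witt vector cohomology}

Let $T$ be smooth and projective of dimension $n$. The slope spectral sequence \cite{Ill} identifies $H^j(T,W\Omega^i_T)\otimes\Kb$ with the part of $H^{i+j}_\crys(T)$ with slopes in $[i,i+1)$. All slopes lie in $[0,n]$, so Poincar\'e duality gives
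\begin{equation}\label{eq:slopes}
\begin{aligned}
H^i(T,W\OO_T)\otimes\Kb&=H^i_\crys(T)_{<1},\\
H^j(T,W\omega_T)\otimes\Kb&=H^{n+j}_\crys(T)_n=\bigl(H^{n-j}_\crys(T)_0\bigr)^\vee.
\end{aligned}
\end{equation}
The slope zero part has the same dimension as $H^i(T,\Q_p)$.

A character $\chi$ of $\pi_1(A)$ of finite order defines a cyclic \'etale cover $u\colon A_\chi\to A$, with group $G$ say. We put
\[
L_\chi=(u_*\Ql\otimes\chi)^G,\qquad[\chi]=(u_*W\OO_{A_\chi}\otimes\Kb\otimes\chi)^G.
\]
Kummer theory identifies $\hat A'$ with the group of characters of order prime to $p$. We normalize this so that $[\alpha]$ is the Teichm\"uller lift of $\alpha$, with scalars extended to $\Kb$. Thus cohomology twisted by $L_\alpha$ and cohomology twisted by $[\alpha]$ are corresponding isotypic parts of the cohomology of $T_\alpha=T\times_AA_\alpha$.

\subsection{Coniveau and slopes}

Let $N^i(T)\subset H^i(T)$ be the space of classes vanishing on some dense open subset.

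\begin{lemma}\label{lem:grading}
Let $g\colon T\to A$ be a morphism with $T$ smooth projective, and let a finite group $G$ act on $T$. There are gradings $H^i(T)=\bigoplus_{\lambda\in\Q}H^i(T)_\lambda$ and $H^i(A)=\bigoplus_{\lambda\in\Q}H^i(A)_\lambda$, compatible with cup product, $g^*$ and $G$, with the following properties.
\begin{enumerate}
\item $H^i(T)_\lambda$ and $H^i_\crys(T)_\lambda$ have the same character as representations of $G$, and $\dim H^i(A)_\lambda=\dim H^i_\crys(A)_\lambda$.
\item $N^i(T)\subset H^i(T)_{\ge1}$.
\end{enumerate}
Given finitely many quotients of $A$, we can arrange that the statements about $A$ hold for them too.
\end{lemma}

\begin{proof}
Choose a dense open $U\subset T$ on which all the spaces $N^i(T)$ vanish. Spread out the data over a smooth connected $\mathbb F_p$-scheme $S$ of finite type. After shrinking $S$, the $\ell$-adic cohomology of the fibres of $T$, $A$ and $U$ is lisse and compatible with base change. We can also assume that the Newton polygons of the fibres of $T$ and $A$ are constant. There are then slope filtrations in the family \cite{Kat}. They are $G$-stable, so the character of $G$ on each slope is constant.

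Specialize to a closed point $s\in S$, with residue field of cardinality $Q$. Grade $H^i(T)=H^i(T_{\bar s})$ by the $p$-adic valuations of the Frobenius eigenvalues, normalized so that $Q$ has valuation $1$. Do the same for $A$ and the given quotients. By \cite{KM}, the product of an element of $G$ with a power of Frobenius has the same trace on $\ell$-adic and on crystalline $H^i$. This gives (1).

By purity and de Jong's theorem \cite{dJ}, the kernel of $H^i(T_{\bar s})\to H^i(U_{\bar s})$ is spanned by Gysin images of groups $H^{i-2c}(D)(-c)$, with $D$ smooth projective and $c\ge1$. The eigenvalues on $H^{i-2c}(D)$ are algebraic integers, which gives (2).
\end{proof}

Together with \eqref{eq:slopes}, the lemma implies the following.

\begin{corollary}\label{cor:coniveau}
Let $\rho$ be a representation of $G$, and suppose $(H^i(T)\otimes\rho)^G$ is contained in $N^i(T)\otimes\rho$. Then
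\[
(H^i(T,W\OO_T)\otimes\Kb\otimes\rho)^G=0,\qquad(H^{n-i}(T,W\omega_T)\otimes\Kb\otimes\rho^\vee)^G=0.
\]
\end{corollary}

\subsection{Perverse sheaves on abelian varieties}

Call a perverse sheaf on $A$ \emph{geometric} if it is a direct summand of a finite sum of sheaves $\pH^j(\R g_*\Ql)$, for morphisms $g\colon T\to A$ with $T$ smooth projective. By the decomposition theorem \cite{BBD}, $\R g_*\Ql$ is a direct sum of shifts of simple geometric perverse sheaves. The class is stable under tensoring with $L_\chi$, and under taking perverse cohomology of direct images along quotients.

A subset of a coset is \emph{thin} if it lies in a finite union of strictly smaller cosets. For a perverse sheaf $P$, put
\[
V^i(P)=\{\alpha\in\hat A'\mid H^i(A,P\otimes L_\alpha)\ne0\},\qquad\Sigma(P)=\bigcup_{i\ne0}V^i(P).
\]

\begin{theorem}[\cite{Wei}; see also \cite{FFK}]\label{thm:weissauer}
If $k=\overline{\mathbb F}_p$ and the perverse sheaf $P$ is defined over a finite field, then $\Sigma(P)$ is thin in $\hat A'$.
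\end{theorem}

We need this over an arbitrary $k$. The point requiring care is that $A$ can acquire new abelian subvarieties when it is specialized to a finite field.

\begin{proposition}\label{prop:thin}
If $P$ is geometric, then $\Sigma(P)$ is thin in $\hat A'$.
\end{proposition}

\begin{proof}
It is enough to treat $P=\pH^j(\R g_*\Ql)$.

\step{Step 1: Specialization.}
Spread out $g$ and a polarization of $A$ over a smooth connected $\mathbb F_p$-scheme $S$ with function field $k_0\subset k$. Relative perverse truncation \cite{HS} extends $P$ to a complex whose fibres are perverse. After shrinking $S$, this complex is locally acyclic over $S$. Fix a geometric point $s$ over a closed point of $S$. Specialization identifies $\hat A'$ with $\hat A_s'$, and by proper base change it identifies $\Sigma=\Sigma(P)$ with $\Sigma(P_s)$.

\step{Step 2: The shape of $\Sigma$ on the special fibre.}
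Let $C=\alpha+\hat B'$ be any coset in $\hat A_s'$, with quotient $\pi\colon A_s\to B$. Put $Q^i=\pH^i\R\pi_*(P_s\otimes L_\alpha)$. By Theorem \ref{thm:weissauer}, for $\beta$ outside a thin subset of $\hat B'$ we have
\[
\dim H^i(A_s,P_s\otimes L_{\alpha+\beta})=\chi(B,Q^i\otimes L_\beta)=\chi(B,Q^i)
\]
for all $i$. The last equality is Deligne's theorem that, on a proper variety, \'etale locally isomorphic complexes have the same Euler characteristic \cite{IllEP}. Hence either $C\cap\Sigma$ or $C\setminus\Sigma$ is thin in $C$. By induction on the dimension, $\Sigma$ is covered by finitely many cosets $C_j=\alpha_j+\hat B_j'$ such that $C_j\setminus\Sigma$ is thin in $C_j$. We may assume that none of them contains another.

\step{Step 3: The subvarieties $\hat B_j\subset\hat A_s$ come from $\hat A$.}
The absolute Galois group $\Gamma$ of $k_0$ acts on the characters of $\pi_1(A)$ and preserves $\Sigma$. For $\gamma\in\Gamma$, the set $\gamma C_j$ is therefore covered by the $C_m$ and by the $\gamma$-images of finitely many cosets strictly contained in $C_j$. The group $\hat B_j'$ is divisible, so it has no proper subgroup of finite index. By B.~H.~Neumann's lemma, it is not a finite union of translates of proper subgroups. Thus $\gamma C_j\subset C_m$ for some $m$. Applying this to $\gamma^{-1}$ as well, we see that $\Gamma$ permutes the $C_j$.

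The actions of $\Gamma$ on characters and on torsion points of $\hat A$ differ by the cyclotomic character. So an open subgroup of $\Gamma$ preserves $V_\ell\hat B_j\subset V_\ell\hat A_s=V_\ell\hat A$. This subgroup commutes with the orthogonal projector $e\in\operatorname{End}(\hat A_s)\otimes\Q$ onto $\hat B_j$, defined by the polarization. By Tate's conjecture for endomorphisms over finitely generated fields of characteristic $p$, due to Zarhin and Mori (see \cite{MB}), we get $e\in\operatorname{End}(\hat A)\otimes\Q_\ell$. But $\operatorname{End}(\hat A)\otimes\Q$ is a rational subspace of $\operatorname{End}(\hat A_s)\otimes\Q$, so it contains $e$. Hence $\hat B_j$ is the specialization of an abelian subvariety of $\hat A$. It is a proper subvariety, since $\Sigma$ is thin in $\hat A'_s$.
\end{proof}

\begin{definition}
A simple perverse sheaf $P$ on $A$ is \emph{primitive} if it is not of the form $L_\chi\otimes\pi^*Q[b]$, where $\chi$ has finite order, $\pi\colon A\to B$ is a quotient of relative dimension $b>0$, and $Q$ is perverse on $B$.
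\end{definition}

The complex analogue of the next statement is due to Schnell \cite{Sch}. For its first half over finite fields, see \cite{FFK}.

\begin{proposition}\label{prop:codim}
If $P$ is geometric, then $V^i(P)$ lies in finitely many cosets of codimension at least $|i|$. If moreover $P$ is simple and primitive and $i\ne0$, the codimension can be taken greater than $|i|$.
\end{proposition}

\begin{proof}
We induct on $\dim A$, and may assume $i\ne0$. By Proposition \ref{prop:thin}, it suffices to bound the intersection of $V^i(P)$ with a coset $\alpha+\hat B'$ of codimension $b>0$. We have
\[
\R\pi_*(P\otimes L_\alpha)\cong\bigoplus_{|j|\le b}Q^j[-j]
\]
with $Q^j$ geometric. The perverse sheaves $\pi^*Q^{-b}[b]$ and $\pi^*Q^b[b]$ are respectively a subobject and a quotient of $P\otimes L_\alpha$ \cite[4.2.4--4.2.6]{BBD}. So $Q^{\pm b}=0$ if $P$ is simple and primitive.

If $\alpha+\beta\in V^i(P)$, then $\beta\in V^{i-j}(Q^j)$ for some $j$. By induction, these points lie in finitely many cosets of codimension at least $b+|i-j|\ge|i|+b-|j|$ in $\hat A'$. This proves both claims.
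\end{proof}

\section{Chen-Jiang decompositions for Witt canonical sheaves}

\subsection{Generic vanishing}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We induct on $\dim A$. Put $m=\dim f(X)$. If $m\le i$, the single coset $\hat A'$ will do, so suppose $m>i$.

Write $\R f_*\Ql\cong\bigoplus_aP_a[-d_a]$, with the $P_a$ simple and geometric. If the support of $P_a$ is all of $f(X)$, then generically $P_a[-d_a]$ is a local system in degree $d_a-m$, and so $d_a\ge m>i$. For $\alpha\notin\Sigma(P_a)$, such a summand contributes nothing to $H^i(X,f^*L_\alpha)$. The other summands vanish on a dense open subset $U\subset f(X)$.

By Proposition \ref{prop:thin}, it follows that $H^i(X,f^*L_\alpha)$ restricts to zero on $f^{-1}(U)$ for all $\alpha$ outside a thin set. For these $\alpha$, Corollary \ref{cor:coniveau} applied to $X_\alpha$ gives $\alpha\notin V^i_W(f)$. Thus $V^i_W(f)$ lies in finitely many cosets $\alpha+\hat B'$ with $\dim B<\dim A$.

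Fix one of them. For $\beta\in\hat B'$, the cohomology of $[\alpha+\beta]$ on $X$ is a direct summand of the cohomology of $[\beta]$ on $X_\alpha$. Each connected component of $X_\alpha$ has the same image in $B$ as $X$ does. Applying the induction hypothesis to the maps from these components to $B$ gives the required cosets. Finally, if the image of $X$ in $B_j$ has dimension at most $i$, then $m\le i+\dim A-\dim B_j$.
\end{proof}

By \eqref{eq:slopes}, the theorem has the following dual form.

\begin{corollary}
Let $d=\dim X-\dim f(X)$. The set of $\alpha\in\hat A'$ for which $H^j(X,W\omega_X\otimes f^*[\alpha])\otimes\Q\ne0$ lies in finitely many cosets of codimension at least $j-d$.
\end{corollary}

\subsection{The Witt canonical sheaf of an Artin representation}\label{sec:artin}

Let $Z\subset A$ be an integral subvariety, and $\rho$ a representation with finite image of the absolute Galois group of $k(Z)$. A \emph{Galois alteration} of $Z$ is an alteration $g\colon T\to Z$, with $T$ smooth and projective, together with a finite group $G$ of automorphisms of $T$ over $Z$ such that $k(T)^G/k(Z)$ is purely inseparable. By \cite[Theorem 7.3]{dJ}, there is one such that $\rho$ factors through $G$, and any finite number of alterations of $Z$ are dominated by a Galois one. Define
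\[
W\omega(Z,\rho)=(g_*W\omega_T\otimes_W\Kb\otimes\rho)^G.
\]

Independence of $T$ is a simple case of the results of Chatzistamatiou and R\"ulling \cite{CR}, and we recall the reason. Let $h\colon T_1\to T_2$ be a morphism of smooth projective alterations of $Z$ which is Galois with group $H$. Pullback and trace of Witt forms of top degree satisfy
\[
h_*h^*=\deg h,\qquad h^*h_*=\frac{\deg h}{|H|}\sum_{\sigma\in H}\sigma^*.
\]
These identities can be checked on a dense open subset, as a section of $W\omega$ is determined by its restriction there. So, after inverting $\deg h$, the direct image of $W\omega_{T_2}$ is the $H$-invariant part of that of $W\omega_{T_1}$.

In particular, if $f\colon X\to Z$ is an alteration with $X$ smooth projective, then
\begin{equation}\label{eq:perm}
f_*W\omega_X\otimes\Kb\cong W\omega(Z,\rho_X),
\end{equation}
where $\rho_X$ is the permutation representation on the points of the geometric generic fibre. The construction is additive in $\rho$. Since $W\omega$ is compatible with finite \'etale base change, we also have
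\begin{equation}\label{eq:twist}
W\omega(Z,\rho\otimes\chi)\cong[\chi]\otimes W\omega(Z,\rho).
\end{equation}
The cohomology of these sheaves is computed by the following result of Baudin.

\begin{theorem}[\cite{BauGR}]\label{thm:GR}
If $g\colon T\to Z$ is a proper generically finite morphism of varieties with $T$ smooth, then the sheaves $R^jg_*W\omega_T$ with $j>0$ are killed by a power of $p$.
\end{theorem}

It follows that
\begin{equation}\label{eq:coh}
H^j(A,W\omega(Z,\rho))=(H^j(T,W\omega_T)\otimes\Kb\otimes\rho)^G.
\end{equation}

Now let $\pi\colon A\to B$ be a quotient with kernel $C$, and let $\mathscr F=W\omega(Z,\sigma)$ for some $Z\subset B$, with Galois alteration $T\to Z$. We define
\[
\pi^\sharp\mathscr F=W\omega(\pi^{-1}Z,\pi^*\sigma).
\]
This amounts to replacing $T$ by $T\times_BA$. For ordinary canonical sheaves the same operation is $\pi^*$, because $\omega_{A/B}$ is trivial. The next lemma shows that $\pi^\sharp$ has the cohomological behaviour of a pullback.

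\begin{lemma}\label{lem:kunneth}
Let $\alpha\in\hat A'$. If $\alpha\notin\hat B'$, then $H^*(A,\pi^\sharp\mathscr F\otimes[\alpha])=0$. If $\alpha\in\hat B'$, then
\[
H^*(A,\pi^\sharp\mathscr F\otimes[\alpha])\cong H^*(B,\mathscr F\otimes[\alpha])\otimes_WH^*(C,W\omega_C).
\]
\end{lemma}

\begin{proof}
Put $Y=T\times_BA$. In the first case $L_\alpha$ is non-trivial on the fibres of $Y\to T$, so it has no cohomology on $Y$. We conclude by Corollary \ref{cor:coniveau} and \eqref{eq:coh}.

In the second case, absorb $\alpha$ into $\sigma$. Choose a quotient $A\to C_1$ such that $A\to B\times C_1$ is an isogeny. The finite $G$-equivariant map $Y\to T\times C_1$ is an isomorphism on the $\ell$-adic cohomology of the fibres over $T$, hence on $\ell$-adic cohomology. On rational crystalline cohomology it is injective, and so bijective by \cite{KM}. Now take the part of slope $\dim Y$ in the K\"unneth formula, and use \eqref{eq:slopes} and the isogeny $C\to C_1$.
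\end{proof}

\subsection{The decomposition}

Let $\IC(Z,\rho)$ be the intermediate extension of the $\ell$-adic local system defined by $\rho$ on a dense open subset of $Z$. With $T$ and $G$ as above and $n=\dim Z$, the decomposition theorem gives
\begin{equation}\label{eq:IC}
(\R g_*\Ql\otimes\rho)^G\cong\IC(Z,\rho)[-n]\oplus E,
\end{equation}
where $E$ is supported on a proper closed subset of $Z$. In particular $\IC(Z,\rho)$ is geometric.

\begin{proposition}\label{prop:mreg}
If $\rho$ is irreducible and $\IC(Z,\rho)$ is primitive, then $W\omega(Z,\rho)$ is M-regular.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:codim} and \eqref{eq:twist}, it suffices to show for an arbitrary $\rho$ that
\[
H^j(A,\IC(Z,\rho))=0\quad\Longrightarrow\quad H^j(A,W\omega(Z,\rho))=0.
\]
By Verdier duality, the hypothesis says that $H^{-j}(A,\IC(Z,\rho^\vee))=0$. Apply \eqref{eq:IC} to $\rho^\vee$. It shows that $(H^{n-j}(T)\otimes\rho^\vee)^G$ comes entirely from $E$, and so vanishes on a dense open subset of $T$. The conclusion follows from Corollary \ref{cor:coniveau} and \eqref{eq:coh}.
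\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $Z=f(X)$. By \eqref{eq:perm}, it is enough to put $W\omega(Z,\rho)$ in the required form for $\rho$ irreducible. Among all expressions
\[
\IC(Z,\rho)\cong L_\chi\otimes\pi^*Q[b],
\]
with $\chi$ of finite order and $\pi\colon A\to B$ a quotient of relative dimension $b\ge0$, choose one with $b$ maximal. Then $Q$ is simple, and it is primitive by maximality.

If $Z_1$ is the support of $Q$, then $Z=\pi^{-1}Z_1$. The fibres of $\pi$ are connected, so the Galois group of $k(Z)$ surjects onto that of $k(Z_1)$. Hence $Q=\IC(Z_1,\sigma)$ for a representation $\sigma$ with finite image, and $\rho\cong\chi\otimes\pi^*\sigma$. By \eqref{eq:twist},
\[
W\omega(Z,\rho)\cong[\chi]\otimes\pi^\sharp W\omega(Z_1,\sigma),
\]
and $W\omega(Z_1,\sigma)$ is M-regular by Proposition \ref{prop:mreg}.
\end{proof}

\begin{remark}
Let $\mathscr F$ be M-regular and let $\pi$ have relative dimension $b$. By Lemma \ref{lem:kunneth}, the $j$th support locus of $\pi^\sharp\mathscr F$ lies in cosets of codimension greater than $j$ unless $j=b$. So, as over $\mathbb C$, cosets of codimension exactly $j$ are needed only for the summands pulled back along quotients of relative dimension $j$.
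\end{remark}

\section{Splitting off the small slopes}

In this section we prove Theorem \ref{thm:C}. The role of twisting by a character is now played by cup product with a class in $H^1(A)$.

\subsection{Cup product on perverse cohomology}

Let $\Lambda=\mathbb Z_\ell[[T_\ell A]][1/\ell]$. Its $\Ql$-points are the continuous characters of $T_\ell A$ which are residually trivial. A constructible $\Q_\ell$-complex $P$ on $A$ has a Mellin transform. This is a perfect complex of $\Lambda$-modules whose fibre at $\chi$ is $\R\Gamma(A,P\otimes L_\chi)$.

\begin{theorem}[\cite{EK}]\label{thm:EK}
Suppose $P$ is defined over a finitely generated subfield of $k$. Then the locus of characters $\chi$ of $T_\ell A$ as above with $H^i(A,P\otimes L_\chi)\ne0$ is a finite union of torsion translates of formal subtori. In particular, characters of finite order are Zariski dense in it.
\end{theorem}

The proof of the next proposition uses Deligne's principle that purity implies formality.

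\begin{proposition}\label{prop:linear}
Let $P$ be a geometric perverse sheaf on $A$. There are finitely many quotients $B_j$ of $A$, of smaller dimension, such that for every $v\in H^1(A)\setminus\bigcup_jH^1(B_j)$ the complex
\[
\cdots\xrightarrow{v}H^{-1}(A,P)\xrightarrow{v}H^0(A,P)\xrightarrow{v}H^1(A,P)\xrightarrow{v}\cdots
\]
is exact in all non-zero degrees.
\end{proposition}

\begin{proof}
We may assume $P=\pH^w(\R g_*\Q_\ell)$. The logarithm identifies the completion of $\Lambda$ at the trivial character with $R=\prod_{a\ge0}\operatorname{Sym}^aV_\ell A$, the ring of formal functions at $0\in H^1(A,\Q_\ell)$. Let $\mathfrak m$ be its maximal ideal. Let $M^\bullet$ be a minimal complex of free $R$-modules representing the completed Mellin transform. Then $M^i/\mathfrak mM^i=H^i(A,P)$, and up to sign the linear part of the differential is cup product with the tautological class.

\step{Step 1: The differential is linear.}
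Specialize to a finite field as in the proof of Proposition \ref{prop:thin}. Frobenius acts on the Mellin transform, semilinearly over its action on $R$. A quasi-isomorphism of minimal complexes is an isomorphism, so the action is represented by a semilinear automorphism $\varphi$ of $M^\bullet$.

The space $H^i(A,P)$ is a subquotient of $H^{w+i}(T)$, hence pure of weight $w+i$, while $V_\ell A$ is pure of weight $-1$. So $\mathfrak m^aM^i/\mathfrak m^{a+1}M^i$ is pure of weight $w+i-a$. Decompose each $M^i/\mathfrak m^NM^i$ according to the weights of $\varphi$, and pass to the limit. We obtain
\[
M^i=\prod_{a\ge0}H^i(A,P)\otimes\operatorname{Sym}^aV_\ell A,
\]
where the $a$th factor is the part of weight $w+i-a$. The differential commutes with $\varphi$, so it sends $H^i(A,P)$ into $H^{i+1}(A,P)\otimes V_\ell A$.

\step{Step 2: Locating the failure of exactness.}
Let $\Sigma\subset H^1(A)$ be the closed cone of those $v$ for which exactness fails in a non-zero degree. By Step 1, the formal germ of $\Sigma$ at $0$ is the germ, at the trivial character, of the locus where $P\otimes L_\chi$ has cohomology in a non-zero degree. By Theorem \ref{thm:EK} and Proposition \ref{prop:thin}, that locus lies in finitely many translates of the character spaces of quotients $B_j$ of smaller dimension. The translates passing through the trivial character have germs $H^1(B_j)$. Since $\Sigma$ is a cone, it is contained in $\bigcup_jH^1(B_j)$.
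\end{proof}

\subsection{Classes of slope zero}

Fix $f\colon X\to A$ and gradings as in Lemma \ref{lem:grading}. Cup product with a class in $H^1(A)_0$ preserves each $H^*(X)_\lambda$.

\begin{proposition}\label{prop:exact}
Let $\pi\colon A\to B$ be a quotient such that $\pi\circ f$ is generically finite onto its image. There are finitely many quotients $B_j$ of $B$, of smaller dimension and independent of the gradings, with the following property. For $\lambda<1$ and
\[
v\in\bigl(H^1(A)_0\cap H^1(B)\bigr)\setminus\bigcup_jH^1(B_j),
\]
the sequence
\begin{equation}\label{eq:complex}
0\to H^0(X)_\lambda\xrightarrow{v}H^1(X)_\lambda\xrightarrow{v}\cdots\xrightarrow{v}H^n(X)_\lambda
\end{equation}
is exact.
\end{proposition}

\begin{proof}
By the decomposition theorem, $\R(\pi f)_*\Ql\cong P[-n]\oplus E$, with $P$ geometric and $E$ supported on a proper closed subset of the image of $X$. Thus
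\[
H^*(X)=H^{*-n}(B,P)\oplus H^*(B,E)
\]
as modules over $H^*(B)$. The classes in the second summand vanish on a dense open subset of $X$, so they lie in $H^*(X)_{\ge1}$ by Lemma \ref{lem:grading}. Consider the maps
\[
H^*(X)_\lambda\to H^{*-n}(B,P)\to H^*(X)_\lambda,
\]
each of which is the inclusion into $H^*(X)$ followed by a projection. Both commute with $v$. Their composition is the identity, because the projection onto $H^*(X)_\lambda$ kills $H^*(B,E)$. So $(H^*(X)_\lambda,v)$ is a direct summand of $(H^{*-n}(B,P),v)$, and Proposition \ref{prop:linear} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By hard Lefschetz, $H^i(X)_\lambda=0$ for $i>n$ and $\lambda<1$. So whenever \eqref{eq:complex} is exact, the cokernel of its last map has dimension $\chi_\lambda(X)$. Put $V=H^1(A)_0$, a vector space of dimension $r$.

\step{Step 1: The sign of $\chi_\lambda(X)$.}
Apply Proposition \ref{prop:exact} with $B=A$, and choose the gradings so that Lemma \ref{lem:grading} also holds for the resulting quotients $B_j$. Under the hypothesis of (1), the kernel of $A\to B_j$ has positive $p$-rank. Hence $V\cap H^1(B_j)$ is a proper subspace of $V$. For general $v\in V$ the sequence \eqref{eq:complex} is therefore exact, and $\chi_\lambda(X)\ge0$.

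\step{Step 2: The bound on $\chi_0(X)$.}
Assume the hypothesis of (2), and write $H^i=H^i(X)_0$. Given $0\ne v\in V$, choose a quotient $B$ of least dimension with $v\in H^1(B)$. Then $B\ne0$, and Proposition \ref{prop:exact} applies to $B$ and $v$. So \eqref{eq:complex} is exact for \emph{every} non-zero $v\in V$. In particular $\chi_0(X)\ge0$, and we may assume $r>n$.

Let $S$ be the local ring of the affine space $V$ at the origin. Cup product defines a minimal complex of free modules
\[
0\to H^0\otimes S\to H^1\otimes S\to\cdots\to H^n\otimes S.
\]
Off the closed point it is exact, and the cokernel $M$ of the last map is locally free of rank $\chi_0(X)$. By the acyclicity lemma of Peskine and Szpiro, the complex is a resolution of $M$. Since $H^0\ne0$, the module $M$ has projective dimension $n\ge1$ and depth $r-n$. It is thus an $(r-n)$th syzygy which is not free. The theorem of Evans and Griffith \cite{EG} says that a non-free $s$th syzygy over a regular local ring containing a field has rank at least $s$. Hence $\chi_0(X)\ge r-n$.

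\step{Step 3: The bound on $h^i(X,\OO_X)$.}
Let $1\le i\le\min(n,r)$, and let $U\subset V$ be a subspace of dimension $i$. On the projective space $\mathbb P^{i-1}$ of lines in $U$, we have an exact sequence
\[
0\to H^0\otimes\OO(-i)\to\cdots\to H^{i-1}\otimes\OO(-1)\to\mathscr Z\to0,
\]
where $\mathscr Z\subset H^i\otimes\OO$ is the image of the next differential. Cup product $\bigwedge^*U\to H^*$ maps the Koszul complex to this sequence, and is an isomorphism on the first term. In both complexes the intermediate terms have no cohomology. So the global sections of both last terms are identified with $H^{i-1}(\mathbb P^{i-1},\OO(-i))$, and $\bigwedge^iU\to H^i$ is injective.

Thus the kernel of $\bigwedge^iV\to H^i$ contains no non-zero decomposable vector. Its projectivization misses a Grassmannian of dimension $i(r-i)$, so $\dim H^i\ge i(r-i)+1$. Finally, the Artin-Schreier sequence gives
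\[
h^i(X,\OO_X)\ge\dim H^i(X,\mathbb F_p)\ge\dim H^i(X,\Q_p)=\dim H^i.\qedhere
\]
\end{proof}

\subsection{The Castelnuovo-de Franchis inequality for weakly ordinary varieties}

Recall that $X$ is \emph{weakly ordinary} if Frobenius acts bijectively on every $H^i(X,\OO_X)$.

\begin{corollary}\label{cor:cdf}
Let $X$ be a weakly ordinary smooth projective variety of dimension $n$, with $q=\dim\operatorname{Alb}(X)>0$. Suppose that the map from $X$ to every non-zero quotient of $\operatorname{Alb}(X)$ is generically finite onto its image. Then
\[
\chi(\omega_X)\ge q-n\qquad\text{and}\qquad p_g(X)\ge n(q-n)+1.
\]
\end{corollary}

\begin{proof}
The space $H^1(\operatorname{Alb}(X),\OO)$ injects into $H^1(X,\OO_X)$ compatibly with Frobenius. So $\operatorname{Alb}(X)$ is ordinary and $r=q\ge n$. Weak ordinarity gives $h^i(X,\OO_X)=\dim H^i(X,\mathbb F_p)$ for all $i$. Since $\R\Gamma(X,\mathbb Z_p)$ is a perfect complex, the Euler characteristics of $X$ with coefficients in $\mathbb F_p$ and in $\Q_p$ agree. Hence $\chi(\omega_X)=\chi_0(X)$, and both inequalities follow from Theorem \ref{thm:C}.
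\end{proof}

Both bounds are attained by a smooth theta divisor in a simple ordinary principally polarized abelian variety of dimension $n+1$.

\begin{thebibliography}{BauGV}

\bibitem[BauEu]{BauEu} J. Baudin, \emph{On the Euler characteristic of weakly ordinary varieties of maximal Albanese dimension}, arXiv:2507.01797.

\bibitem[BauGR]{BauGR} J. Baudin, \emph{A Grauert-Riemenschneider vanishing theorem for Witt canonical sheaves}, arXiv:2506.14647.

\bibitem[BauGV]{BauGV} J. Baudin, \emph{Generic vanishing theory in positive characteristic}, arXiv:2507.00771.

\bibitem[BBD82]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Cat91]{Cat} F. Catanese, \emph{Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations}, Invent. Math. 104 (1991).

\bibitem[CJ18]{CJ} J. A. Chen and Z. Jiang, \emph{Positivity in varieties of maximal Albanese dimension}, J. Reine Angew. Math. 736 (2018).

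\bibitem[CR12]{CR} A. Chatzistamatiou and K. R\"ulling, \emph{Hodge-Witt cohomology and Witt-rational singularities}, Doc. Math. 17 (2012).

\bibitem[dJ96]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[EG81]{EG} E. G. Evans and P. Griffith, \emph{The syzygy problem}, Ann. of Math. 114 (1981).

\bibitem[EK]{EK} H. Esnault and M. Kerz, \emph{\'Etale cohomology of rank one $\ell$-adic local systems in positive characteristic}, arXiv:1908.08291.

\bibitem[Esn03]{Esn} H. Esnault, \emph{Varieties over a finite field with trivial Chow group of $0$-cycles have a rational point}, Invent. Math. 151 (2003).

\bibitem[FFK]{FFK} A. Forey, J. Fres\'an and E. Kowalski, \emph{Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution}, arXiv:2109.11961.

\bibitem[Fil18]{Fil} S. Filipazzi, \emph{Generic vanishing fails for surfaces in positive characteristic}, Boll. Unione Mat. Ital. 11 (2018).

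\bibitem[GL87]{GL87} M. Green and R. Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. 90 (1987).

\bibitem[GL91]{GL91} M. Green and R. Lazarsfeld, \emph{Higher obstructions to deforming cohomology groups of line bundles}, J. Amer. Math. Soc. 4 (1991).

\bibitem[HK15]{HK} C. D. Hacon and S. J. Kov\'acs, \emph{Generic vanishing fails for singular varieties and in characteristic $p>0$}, in Recent Advances in Algebraic Geometry, Cambridge Univ. Press, 2015.

\bibitem[HP16]{HP16} C. D. Hacon and Zs. Patakfalvi, \emph{Generic vanishing in characteristic $p>0$ and the characterization of ordinary abelian varieties}, Amer. J. Math. 138 (2016).

\bibitem[HP]{HP22} C. D. Hacon and Zs. Patakfalvi, \emph{Generic vanishing in characteristic $p>0$ and the geometry of theta divisors}, arXiv:2009.12041.

\bibitem[HS23]{HS} D. Hansen and P. Scholze, \emph{Relative perversity}, Comm. Amer. Math. Soc. 3 (2023).

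\bibitem[Ill79]{Ill} L. Illusie, \emph{Complexe de de Rham-Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

\bibitem[Ill81]{IllEP} L. Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler-Poincar\'e (d'apr\`es P. Deligne)}, Ast\'erisque 82--83 (1981).

\bibitem[Kat79]{Kat} N. M. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).

\bibitem[KM74]{KM} N. M. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[KW15]{KW} T. Kr\"amer and R. Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. 24 (2015).

\bibitem[LP10]{LP} R. Lazarsfeld and M. Popa, \emph{Derivative complex, BGG correspondence, and numerical inequalities for compact K\"ahler manifolds}, Invent. Math. 182 (2010).

\bibitem[MB85]{MB} L. Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque 129 (1985).

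\bibitem[PP09]{PP} G. Pareschi and M. Popa, \emph{Strong generic vanishing and a higher-dimensional Castelnuovo-de Franchis inequality}, Duke Math. J. 150 (2009).

\bibitem[PPS17]{PPS} G. Pareschi, M. Popa and C. Schnell, \emph{Hodge modules on complex tori and generic vanishing for compact K\"ahler manifolds}, Geom. Topol. 21 (2017).

\bibitem[PS13]{PS} M. Popa and C. Schnell, \emph{Generic vanishing theory via mixed Hodge modules}, Forum Math. Sigma 1 (2013).

\bibitem[Sch15]{Sch} C. Schnell, \emph{Holonomic D-modules on abelian varieties}, Publ. Math. IH\'ES 121 (2015).

\bibitem[Sim93]{Sim} C. Simpson, \emph{Subspaces of moduli spaces of rank one local systems}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993).

\bibitem[Vil20]{Vil} M. B. Villadsen, \emph{Chen-Jiang decompositions for projective varieties, without Hodge modules}, arXiv preprint, 2020.

\bibitem[Wei]{Wei} R. Weissauer, \emph{Vanishing theorems for abelian varieties over finite fields}, arXiv:1407.0844.

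\end{thebibliography}
\end{document}
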